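\documentclass[10pt]{amsart}
\usepackage{amssymb,amsfonts,amsthm,amsmath}
\usepackage[margin=1.3in]{geometry}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bL}{\mathbf{L}}
\newcommand{\bN}{\mathbf{N}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\bU}{\mathbf{U}}
\newcommand{\et}{\text{\'et}}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Spec}{Spec}

\theoremstyle{definition}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{corollary}[subsection]{Corollary}
\newtheorem{lemma}[subsection]{Lemma}
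\newtheorem{definition}[subsection]{Definition}
\newtheorem{example}[subsection]{Example}
\newtheorem{remark}[subsection]{Remark}
\newtheorem*{maintheorem}{Theorem}

\begin{document}
\title{No single height detects good groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
At the prime $2$ we construct, for every $n\geq 1$, a finite group whose Morava $K$-theory is concentrated in even degrees at all heights up to $n$ and at no greater height. The main ingredient is a freeness theorem for the Morava $E$-theory of finite orthogonal groups, which we prove by stratifying a quadric by Deligne--Lusztig varieties. As an application we show that the loss of height in the centralizer theorem of Barthel and Stapleton is sharp.
\end{abstract}

\maketitle

\section{Introduction and outline}

Transchromatic character theory carries information about a finite group from one chromatic height down to the heights below it. It is natural to ask whether anything travels in the other direction, so that a calculation at one sufficiently large height would settle a question at all heights. We consider this for the most basic such question, whether the Morava $K$-theory of the group is even, and show that at the prime $2$ no height is large enough.

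Call a finite group $G$ \emph{$E_n$-good} if $E_n^*(BG)$ is free and even, or equivalently if $K(n)^*(BG)$ is even. Call it \emph{good} if this holds for all $n$. Hopkins, Kuhn, and Ravenel \cite{hkr} proved that many groups are good and conjectured that all of them are. Kriz \cite{kriz} found a counterexample at $p=3$, and Kriz and Lee \cite{krizlee} showed that at every odd prime the Sylow $p$-subgroup of $GL_4(\F_p)$ is not $E_n$-good for any $n\geq 2$. Ravenel, Wilson, and Yagita \cite{rwy} showed that evenness at infinitely many heights implies evenness at all heights. Minami \cite{minami} strengthened this to the statement that evenness at height $n+1$ implies evenness at height $n$. Every finite group is $E_1$-good, so the heights at which $G$ is good are recorded by one number,
\[
\hgt(G)=\sup\{n \mid G \text{ is } E_n\text{-good}\}\in\{1,2,\ldots,\infty\}.
\]
Barthel and Stapleton \cite{bs} proved that centralizers in good groups are good. Their argument gives
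\begin{equation}\label{bsineq}
\hgt(C_G(\alpha))\geq \hgt(G)-h
\end{equation}
for the centralizer of any $h$-tuple $\alpha$ of commuting elements of $p$-power order. To our knowledge, the only values of $\hgt(G)$ that appear in the literature are $1$ and $\infty$.

Our approach is to separate the source of the odd classes from the mechanism that controls the height at which they appear. The source is a good $2$-group $D$ with a character $\tau\colon D\to C_2$ whose kernel is not $E_2$-good. The mechanism is the spinor norm $\theta\colon O_N(\F_q)\to C_2$ of a finite orthogonal group in odd characteristic. We prove that $\theta$ makes
\[
E_n^0(BO_N(\F_q)) \text{ a free module over } E_n^0(BC_2) \text{ whenever } N>2^n.
\]
In this range the fiber product of $\theta$ and $\tau$ has the $E_n$-cohomology of a sum of copies of $BD$. For $q=3$ and $N\leq 2^n$, on the other hand, its cohomology contains that of $\ker\tau$ as a summand. This leads to our main result, in which $O_N(\F_3)$ is the isometry group of the sum of $N$ squares.

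\begin{maintheorem}
Let $p=2$. There is a group $D$ of order $2^{17}$ with a character $\tau\colon D\to C_2$ such that the groups
\[
\Gamma_N=\{(g,d)\in O_N(\F_3)\times D \mid \theta(g)=\tau(d)\}
\]
have the following property. For $n\geq 2$, $K(n)^*(B\Gamma_N)$ is concentrated in even degrees if and only if $N>2^n$. In particular, $\hgt(\Gamma_{2^n+1})=n$ for every $n\geq 1$.
\end{maintheorem}

Thus the converse of Minami's theorem fails at every height, even for classifying spaces of finite groups, and no finite set of heights detects goodness. The same groups give equality in \eqref{bsineq} for all $h$ and all finite values of $\hgt(G)>h$. The method is specific to the prime $2$, and we prove nothing at odd primes.

The freeness theorem combines two known ideas. The first is that a quadric of dimension at least $2^n-1$ behaves in Morava $K$-theory as if it had a point. We use an equivariant form of this fact from the theory of Morava motives, for which see \cite{ss,glps}. The second is the decomposition of a quadric over $\overline{\F}_q$ into Deligne--Lusztig varieties \cite{dl,lusztig}; see also \cite{hlz}. For earlier work on the chromatic cohomology of finite groups of Lie type, by different methods, see \cite{tanabe,hms}.

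Section \ref{sec:flat} develops the formalism of flat characters and constructs $D$. Section \ref{sec:etale} sets up Morava $E$-theory for varieties in odd characteristic, and Section \ref{sec:quadric} proves the freeness theorem. Section \ref{sec:main} treats the range $N\leq 2^n$ and proves the main theorem. The last section contains the application to centralizers and some examples.

\section{Flat characters}\label{sec:flat}

\subsection{Recollections}\label{recollections}
From now on $p=2$. We write $E=E_n$ for Morava $E$-theory of height $n\geq 1$, $\fm$ for the maximal ideal of $E^0$, and $\kappa$ for the residue field. We use periodicity to place Chern classes in degree $0$, and we use the following facts about a finite group $G$.
\begin{enumerate}
\item The $E^*$-module $E^*(BG)$ is finitely generated. It is free and even if and only if $K(n)^*(BG)$ is even \cite[Section 8]{hs}.
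\item Every finite group is $E_1$-good \cite{kuhn}, and $E_{n+1}$-good groups are $E_n$-good \cite{minami}, \cite[Section 7]{bs}.
\item Abelian groups and dihedral $2$-groups are good. Goodness is preserved by products and by wreath products with $C_2$, and a group with a good Sylow $2$-subgroup is good \cite{hkr,hunton,schuster}.
\item If $G$ is $E_n$-good, then $E^0(BG)$ embeds naturally in a ring of conjugation-invariant functions on commuting $n$-tuples of elements of $2$-power order \cite[Theorem C]{hkr}.
\end{enumerate}
Since $BG$ is connected, an element of $E^0(BG)$ is a unit as soon as its restriction to the trivial subgroup is a unit. In particular $E^0(BG)$ is local. We set
\[
R=E^0(BC_2)=E^0[[x]]/[2](x), \qquad\text{so that}\qquad R/\fm=\kappa[x]/(x^{2^n}).
\]
The transfer from the trivial subgroup sends $1$ to $\langle 2\rangle(x)=[2](x)/x$. Modulo $\fm$ this is a nonzero scalar multiple of $x^{2^n-1}$.

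\subsection{Base change}
A \emph{character} of $G$ will mean a homomorphism $G\to C_2=\{\pm1\}$.

\begin{definition}
A character $\theta$ of $G$ is \emph{flat at height $n$} if $E^*(BG)$ is even and $\theta^*$ makes $E^0(BG)$ a free $R$-module.
\end{definition}

A flat character is surjective. The next result is a standard instance of the Eilenberg--Moore isomorphism, and we include the short proof.

\begin{proposition}\label{basechange}
Let $\theta\colon G\to C_2$ be flat at height $n$, and let $r$ be the rank of $E^0(BG)$ over $R$. For any character $\tau\colon D\to C_2$ there is an isomorphism of $E^*$-modules
\[
E^*(B(G\times_{C_2}D))\cong E^*(BD)^{\oplus r}.
\]
\end{proposition}
\begin{proof}
Let $G_0=\ker\theta$. Then $C_2=\langle\gamma\rangle$ acts on $E^{BG_0}$ with homotopy fixed points $E^{BG}$. An $R$-basis of $E^0(BG)$ gives an equivariant map $E^{\oplus r}\to E^{BG_0}$, with trivial action on the source, which is an equivalence on homotopy fixed points. Its cofiber $Z$ therefore satisfies $Z^{hC_2}=0$.

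Let $S$ be the unit circle in the complex sign representation. The Thom isomorphism shows that $F(S_+,Z)^{hC_2}=0$. This spectrum is the fiber of $1-\gamma\colon Z\to Z$, so $1-\gamma$ is bijective on $\pi_*Z$. Since $(1-\gamma)^2=2(1-\gamma)$, so is $2$. As $Z$ is $2$-complete, it follows that $Z=0$.

Finally, $B(G\times_{C_2}D)\simeq (BG_0)_{hD}$, where $D$ acts through $\tau$. Take homotopy fixed points of the equivalence $E^{\oplus r}\simeq E^{BG_0}$ for this action.
\end{proof}

\begin{lemma}\label{criteria}
\leavevmode
\begin{enumerate}
\item A nontrivial character of a finite cyclic group is flat at every height.
\item If $\theta_1\colon G_1\to C_2$ is flat at height $n$ and $\theta_2$ is any character of an $E_n$-good group $G_2$, then the character $\theta_1\theta_2$ of $G_1\times G_2$ is flat at height $n$.
\end{enumerate}
\end{lemma}
\begin{proof}
By Nakayama's lemma and a comparison of ranks, an $R$-module $M$ that is finite and free over $E^0$ is free over $R$ as soon as $M/\fm$ is free over $R/\fm$.

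For (1) we may assume that the group has order $2^a$. Then $M/\fm=\kappa[y]/(y^{2^{na}})$, and $x$ acts as a unit multiple of $y^{2^{n(a-1)}}$. This module is free over $\kappa[x]/(x^{2^n})$.

For (2) put $M_i=E^0(BG_i)/\fm$ and let $\mathfrak n$ be the maximal ideal of $M_2$, which is nilpotent. In $M_1\otimes_\kappa M_2$ we have $(\theta_1\theta_2)^*x\equiv\theta_1^*x$ modulo $\mathfrak n$. Thus the powers of $\mathfrak n$ give a finite filtration whose quotients $M_1\otimes_\kappa \mathfrak n^i/\mathfrak n^{i+1}$ are free over $R/\fm$.
\end{proof}

\begin{lemma}\label{trivialaction}
Let $G_0$ be an $E_n$-good subgroup of index $2$ in $G$, and suppose that $G/G_0$ acts trivially on $E^0(BG_0)$. Then the transfer $E^0(BG_0)/\fm\to E^0(BG)/\fm$ is injective.
\end{lemma}
\begin{proof}
The homotopy fixed point spectral sequence $H^s(C_2;E^t(BG_0))\Rightarrow E^{s+t}(BG)$ is concentrated in even $s$ and even $t$, so it collapses. Hence there are classes $b_1,\dots,b_r\in E^0(BG)$ that restrict to a basis of $E^0(BG_0)$. They define an equivariant equivalence $E^{\oplus r}\to E^{BG_0}$, so they form an $R$-basis of $E^0(BG)$. The transfers $\tr\res b_i=\langle2\rangle(x)b_i$ are then linearly independent modulo $\fm$.
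\end{proof}

\subsection{A good group with a bad subgroup}\label{testgroup}
The examples of \cite{kriz,krizlee} are at odd primes, so we construct the $2$-group that we need directly. Let $C=C_2^3$ and let
\[
S=\coprod_{\chi\neq1} C/\ker\chi,
\]
where $\chi$ runs over the seven nontrivial characters of $C$. Put
\[
M=C_2^S,\qquad D=M\rtimes C,\qquad \tau\big((m_s)_{s\in S},c\big)=\prod_{s\in S}m_s,\qquad P=\ker\tau.
\]
Then $|D|=2^{17}$, and $P=M_0\rtimes C$ with $M_0=M\cap P$.

\begin{proposition}\label{test}
The group $D$ is good, and $P$ is not $E_n$-good for any $n\geq2$.
\end{proposition}
\begin{proof}
Let $x_s\in E^0(BM)$ be the Chern class of the $s$-th coordinate character. The monomials $\prod_s x_s^{f(s)}$ with $0\leq f(s)<2^n$ form a basis of $E^0(BM)$, which is permuted by $C$. A monomial with stabilizer $H\leq C$ is the Euler class of a representation of $M$ that extends to $M\rtimes H$. As in \cite[Section 7]{hkr}, these extensions identify $E^{BM}$ equivariantly with a finite sum of modules $E\wedge (C/H)_+$. Hence $E^{BD}$ is a finite sum of modules $E^{BH}$ with $H$ abelian, and $D$ is good.

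By \ref{recollections}(2) it remains to show that $P$ is not $E_2$-good. Suppose that it is, and let $E=E_2$. Any two elements of $P$ lie in $M\rtimes\ker\chi$ for some $\chi\neq1$. For $s\in C/\ker\chi$, the generator of the $s$-th factor of $M$ centralizes this subgroup and does not lie in $P$. So $D/P$ fixes each conjugacy class of commuting pairs in $P$, and by \ref{recollections}(4) it acts trivially on $E^0(BP)$. By Lemma \ref{trivialaction}, $\tr_P^D$ is injective modulo $\fm$.

Let $z=\tr_{M_0}^P(1)$. Its restriction to $C$ is $\tr_1^C(1)$. This is the external product of three copies of $\langle2\rangle(x)$, which is nonzero modulo $\fm$. Thus $z$ is nonzero modulo $\fm$, and we obtain a contradiction by showing that $\tr_P^D(z)$ vanishes modulo $\fm$.

We work modulo $\fm$ and write $x$ for $\tau^*x$. The formal group law has height $2$, so it has no term of degree $2$. It follows that $(a+_Fb)^2=a^2+b^2$ whenever $a^4=b^4=0$. Since $x$ restricts on $M$ to the formal sum of the $x_s$, we get $\res_M(x^2)=\sum_s x_s^2$. Up to a nonzero scalar,
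\[
\tr_P^D(z)=\tr_M^D\tr_{M_0}^M(1)=\tr_M^D\res_M(x^3)=x\sum_{s\in S}\tr_M^D(x_s^2).
\]
Every orbit in $S$ has two points, and their terms in the sum are equal. Hence the sum is zero.
\end{proof}

\section{A short digression on the $E$-theory of varieties}\label{sec:etale}

The varieties of the next section live in odd characteristic, so we need an \'etale version of $E$-theory. Nothing in this section is specific to our situation. Let $k=\overline{\F}_q$ with $q$ odd. For a smooth quasi-projective $k$-variety $X$ define
\[
E^X=R\Gamma(X_{\et};E)^\wedge_2,
\]
the $2$-completion of the \'etale hypercohomology spectrum \cite{thomason} of the constant sheaf $E$. This is an $E_\infty$-algebra over $E$, it is functorial in $X$, and it satisfies \'etale descent.

The \'etale cohomological dimension of $X$ is finite and $R\Gamma(X_{\et};\Z_2)$ is a perfect complex. Hence the Postnikov filtration of $E$ gives a strongly convergent multiplicative spectral sequence
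\begin{equation}\label{ahss}
H^s\big(R\Gamma(X_{\et};\Z_2)\otimes_{\Z_2}E^t\big)\Longrightarrow \pi_{-s-t}E^X,
\end{equation}
and likewise with supports in a closed subset. If a finite group $G$ acts on $X$, we put
\[
E_G^*(X)=\pi_{-*}(E^X)^{hG}.
\]
This is an algebra over $E_G^*(\Spec k)=E^*(BG)$.

\begin{lemma}\label{etale}
The theory $E_G^*$ has the following properties.
\begin{enumerate}
\item An equivariant map that induces an isomorphism on $H^*_{\et}(-;\F_2)$ induces an isomorphism on $E_G^*$.
\item If a normal subgroup $H$ acts freely on $X$, then $E_G^*(X)\cong E^*_{G/H}(X/H)$.
\item Equivariant line bundles have natural Chern classes $c_1\in E^0_G(X)$, and $c_1$ of the trivial bundle is zero. If $V$ is a $k$-representation of $G$ of dimension $N$, then $E_G^*(\PP V)$ is free over $E^*(BG)$ on $1,t,\dots,t^{N-1}$, where $t=c_1(\cO(1))$.
\item For a smooth invariant closed subvariety $i\colon Z\to X$ there is a long exact sequence of $E^*(BG)$-modules
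\[
\cdots\to E_G^*(Z)\xrightarrow{i_*}E_G^*(X)\to E_G^*(X\setminus Z)\to E_G^{*+1}(Z)\to\cdots.
\]
\item If $G$ is trivial and $N>2^n$, the coefficient of $t^{2^n}$ in $c_1(\cO(2))\in E^0(\PP^{N-1})$ is a unit.
\end{enumerate}
\end{lemma}
\begin{proof}
Part (1) follows from \eqref{ahss} and part (2) from descent.

Extend $X\mapsto E^X$ to stacks on the category of smooth varieties by taking limits. The value on $[X/G]$ is then $(E^X)^{hG}$. By (1) the functor is $\mathbb A^1$-invariant, so $E^{B\Gm}\simeq\lim_m E^{\PP^m}$ by \cite[Section 4, Proposition 3.7]{mv}. For $\PP^m$ the spectral sequence \eqref{ahss} collapses. We obtain $E^*(B\Gm)=E^*[[t]]$ for a class $t$ that vanishes at the base point, and pulling back $t$ defines $c_1$.

The projective bundle theorem now holds over any base stack, since it can be checked locally using \eqref{ahss}. This proves (3). It also gives Thom isomorphisms in the usual way, because the Thom space of a bundle $\nu$ is $\PP(\nu\oplus1)/\PP(\nu)$.

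For (4), deformation to the normal bundle $\nu$ gives an equivariant zigzag between the pairs $(X,X\setminus Z)$ and $(\nu,\nu\setminus Z)$. Both maps induce isomorphisms on mod $2$ cohomology by purity \cite[VI.5]{milne}, and hence they induce equivalences on $E$-theory. Combine this with the Thom isomorphism and periodicity.

For (5), let $\cL$ be the universal line bundle on $B\Gm$ and let $e(t)=c_1(\cL^{\otimes2})$. The complement of the zero section of $\cL^{\otimes 2}$ is $B\mu_2=BC_2$, so the Thom isomorphism gives $E^0[[t]]/(e(t))\cong E^0(BC_2)$. The latter is free of rank $2^n$ over $E^0$. Therefore the reduction of $e(t)$ in $\kappa[[t]]$ vanishes to order exactly $2^n$.
\end{proof}

\section{The spinor norm is flat}\label{sec:quadric}

\subsection{Recollections}
Let $V_0$ be a vector space of dimension $N\geq2$ over $\F_q$ with a nondegenerate symmetric bilinear form $b$. Put $V=V_0\otimes k$, $G=O(V_0)$, and $\bG=O(V)$. We write $F$ for the Frobenius of $V$, of $\bG$, and of any other variety defined over $\F_q$. Thus $G=\bG^F$, $F(gv)=F(g)Fv$, and $b(Fv,Fw)=b(v,w)^q$.

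Let $\widetilde\bG\to\bG$ be the pin double cover. It is the group generated in the Clifford algebra by the vectors $w$ with $w^2=b(w,w)=1$, and its kernel $\{\pm1\}$ is central. For $g\in\bG$ the element
\[
\lambda(g)=\tilde g^{-1}F(\tilde g)\in\widetilde\bG
\]
does not depend on the lift $\tilde g$. The restriction of $\lambda$ to $G$ is the \emph{spinor norm} $\theta\colon G\to C_2$. It sends the reflection in $w\in V_0$ to the quadratic residue symbol of $b(w,w)$.

By \cite{cf}, a Sylow $2$-subgroup of an orthogonal group over $\F_q$ is a product of copies of $C_2$ and of iterated wreath products of a dihedral group with $C_2$. So all of these orthogonal groups are good, by \ref{recollections}(3).

\subsection{A stratification of the quadric}\label{strat}
Put $\xi_i(v)=b(v,F^iv)$, and let $Q\subset\PP V$ be the smooth quadric $\xi_0=0$. For $[v]\in Q$, let $d$ be the largest integer such that $v,Fv,\dots,F^{d-1}v$ is a basis of a totally isotropic subspace $U_v$. Let $\cE_v$ be the flag
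\[
\langle v\rangle\subset\langle v,Fv\rangle\subset\dots\subset U_v.
\]
The vector $F^dv$ is isotropic and orthogonal to $Fv,\dots,F^{d-1}v$. So exactly one of the conditions $F^dv\in U_v$ and $\xi_d(v)\neq0$ holds. We write $X_d^+$ and $X_d^-$ for the corresponding subsets of $Q$. They are $G$-invariant, and they are empty for $d>m=\lfloor N/2\rfloor$.

The set $X_d^+$ is a disjoint union of open subsets of the spaces $\PP U$, where $U$ runs over the $F$-stable totally isotropic subspaces of dimension $d$. It is smooth, with tangent space $U_v/\langle v\rangle$ at $[v]$.

The set $X_d^-$ is defined by $\xi_0=\dots=\xi_{d-1}=0$ and $\xi_d\neq0$. Indeed, these conditions force $v,\dots,F^{d-1}v$ to be independent, for otherwise their span would contain $F^dv$. Up to a factor of $2$ when $i=0$, the differential of $\xi_i$ at $v$ is $b(-,F^iv)$. So $X_d^-$ is smooth, with tangent space $U_v^\perp/\langle v\rangle$.

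Finally, order the strata as
\[
X_1^+,\ X_2^+,\ \dots,\ X_m^+,\ X_m^-,\ \dots,\ X_2^-,\ X_1^-.
\]
The union of each initial segment is closed in $Q$. It is either a finite union of linear spaces or the vanishing locus of $\xi_0,\dots,\xi_{d-1}$ for some $d$.

\subsection{The strata as Deligne--Lusztig varieties}
Fix a nonempty stratum $X=X_d^\pm$. We claim that there are vectors $e_1,\dots,e_d,f_1,\dots,f_d$ in $V$ with $b(e_i,e_j)=b(f_i,f_j)=0$ and $b(e_i,f_j)=\delta_{ij}$, such that
\[
Fe_i=e_{i+1},\quad Ff_i=f_{i+1}\quad(i<d),\qquad
(Fe_d,Ff_d)=\begin{cases}(e_1,f_1)& \text{if } X=X_d^+,\\ (f_1,e_1)&\text{if } X=X_d^-.\end{cases}
\]
These formulas define an $\F_q$-form $H_0$ of a hyperbolic space of dimension $2d$, and we need to embed $H_0$ in $V_0$. This is always possible if $2d<N$. If $2d=N$, the isometry class of a form is determined by whether $F$ preserves or exchanges the two families of maximal isotropic subspaces. For $[v]\in X$, the intersection $U_v\cap FU_v$ has codimension $0$ in $U_v$ in the case $+$ and codimension $1$ in the case $-$. The same is true of $\langle e_1,\dots,e_d\rangle$ in $H_0\otimes k$. So $H_0\cong V_0$, which proves the claim.

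Let $W_0=H_0^\perp$ and $W=W_0\otimes k$. Let $\bT\cong\Gm^d$ be the torus of isometries of $H_0\otimes k$ that are diagonal in the basis above, and put $\bL=\bT\times O(W)$. This group is $F$-stable, and
\[
L:=\bL^F=T\times O(W_0)
\]
with $T$ cyclic of order $q^d\mp1$.

Let $\cE$ be the flag defined by $e_1,\dots,e_d$. Its stabilizer in $\bG$ is $\bP=\bL\bU$, where $\bU$ is the unipotent radical. The flag $F\cE$ is defined by $e_2,\dots,e_d,Fe_d$, and its stabilizer is $F\bP=\bL\cdot F\bU$. Put $\bN=\bU\cap F\bU$. This is a product of root subgroups, so it is an affine space, and $\bP\cap F\bP=\bL\bN$. Following \cite{dl}, consider
\[
Y=\{g\in\bG\mid g^{-1}F(g)\in F\bU\},
\]
on which $G\times L$ acts by $(h,l)\cdot g=hgl^{-1}$.

The Lang map $g\mapsto g^{-1}F(g)$ takes $\bG$ to the connected group $SO(V)$, and by Lang's theorem it is a finite \'etale $G$-torsor. Therefore $Y$ is a $G$-torsor over the affine space $F\bU$. In particular $Y$ is smooth, and since $dF=0$ its tangent space at $g$ is $g\Lie(F\bU)$.

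\begin{lemma}\label{torsor}
The formula $\pi(g)=[ge_1]$ defines a $G$-equivariant map $\pi\colon Y\to X$, which is a torsor under $L\bN$.
\end{lemma}
\begin{proof}
Let $g\in Y$ and $v=ge_1$, and write $F(g)=gu$ with $u\in F\bU$. For $1\leq i\leq d$ we have $uFe_i\in Fe_i+\langle e_2,\dots,e_i\rangle$, and $F(ge_i)=guFe_i$. By induction,
\[
F^iv\in g\big(Fe_i+\langle e_2,\dots,e_i\rangle\big)\qquad(1\leq i\leq d).
\]
It follows that $[v]\in X$ and $g\cE=\cE_v$. We also get $gF\cE=F(g)F\cE=F\cE_v$.

Next we show that $\pi$ is smooth. For $a\in\langle e_2,\dots,e_d\rangle$, and in the case $-$ also for $a\in W$, the operator
\[
w\longmapsto b(f_1,w)a-b(a,w)f_1
\]
lies in $\Lie(F\bU)$ and sends $e_1$ to $a$. By the description of the tangent spaces in \ref{strat}, $d\pi$ is surjective.

To see that $\pi$ is surjective, let $[v]\in X$. By Witt's extension theorem there is $g\in\bG$ with $ge_i=F^{i-1}v$ for $1\leq i\leq d$ and, in the case $-$, with $gf_1=\xi_d(v)^{-1}F^dv$. In both cases $g\cE=\cE_v$ and $gF\cE=F\cE_v=F(g)F\cE$. Hence $g^{-1}F(g)=ul$ with $u\in F\bU$ and $l\in\bL$. Since $\det l=1$, the element $l$ lies in the connected group $\bT\times SO(W)$. By Lang's theorem $l=yF(y)^{-1}$ for some $y$ in this group. Then $(gy)^{-1}F(gy)=y^{-1}uy$, so $gy\in Y$, and $\pi(gy)=[v]$.

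If $g$ and $gh$ lie in the same fiber of $\pi$, the first paragraph shows that $h$ fixes both $\cE$ and $F\cE$. So $h=l\nu$ with $l\in\bL$ and $\nu\in\bN$. For any such $h$, the element $(gh)^{-1}F(gh)$ lies in $F\bP$, and its image in $F\bP/F\bU=\bL$ is $l^{-1}F(l)$. Thus $gh\in Y$ if and only if $l\in L$, and then $\pi(gh)=\pi(g)$.

We have shown that the closed immersion $Y\times L\bN\to Y\times_XY$ given by $(g,h)\mapsto(g,gh)$ is bijective. Its target is smooth, so it is an isomorphism.
\end{proof}

\begin{proposition}\label{stratum}
There is an isomorphism of $R$-algebras $E_G^*(X)\cong E^*(BL)$, where $R$ acts through $\theta$ on the left and through $\theta|_L$ on the right. Moreover, $\theta|_L$ is flat at every height.
\end{proposition}
\begin{proof}
We begin with the second statement. Fix a unit vector $w_0$ in the plane $\langle e_1,f_1\rangle$. As $w$ runs over the unit vectors of this plane, the products $w_0w$ form a connected curve in the preimage $\widetilde\bT$ of $\bT$, and this curve contains $1$ and $-1$. So $\widetilde\bT$ is connected. By Lang's theorem there is $\tilde y\in\widetilde\bT$ with $\tilde y^{-1}F(\tilde y)=-1$. Its image $y$ lies in $T$ and satisfies $\theta(y)=-1$. Since $O(W_0)$ is good, Lemma \ref{criteria} shows that $\theta|_L$ is flat.

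By Lemma \ref{torsor}, the map $Y/L\to X$ is \'etale locally trivial with fiber the affine space $\bN$. Parts (1) and (2) of Lemma \ref{etale} give isomorphisms
\[
E_G^*(X)\cong E_G^*(Y/L)\cong E_{G\times L}^*(Y)\cong E_L^*(F\bU)\cong E^*(BL).
\]
It remains to see that the two $R$-algebra structures on $E^*_{G\times L}(Y)$, coming from $G$ and from $L$, are equal.

An affine space in odd characteristic has no connected \'etale double cover. So the preimage of $F\bU$ in $\widetilde\bG$ is $\{\pm1\}\times\bU'$, where $\bU'$ is the identity component. Define a morphism $\epsilon\colon Y\to\{\pm1\}$ by $\lambda(g)\in\epsilon(g)\bU'$. For $h\in G$ and $l\in L$ we have
\[
\lambda(hgl^{-1})=\theta(h)\theta(l)\,\tilde l\lambda(g)\tilde l^{-1},
\]
and $\tilde l$ normalizes $\bU'$. Hence $\epsilon(hgl^{-1})=\theta(h)\theta(l)\epsilon(g)$. In other words, $\epsilon$ is an equivariant map from $Y$ to $(G\times L)/\Delta$, where $\Delta=\{(h,l)\mid\theta(h)=\theta(l)\}$. Therefore $E^*(B(G\times L))\to E^*_{G\times L}(Y)$ factors through $E^*(B\Delta)$, where the two structures agree.
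\end{proof}

We can now prove the freeness theorem.

\begin{theorem}\label{flat}
Let $q$ be odd and let $V_0$ be a nondegenerate quadratic space over $\F_q$ of dimension $N>2^n$. Then the spinor norm of $O(V_0)$ is flat at height $n$.
\end{theorem}
\begin{proof}
By Proposition \ref{stratum}, the equivariant cohomology of each stratum is even, and in degree $0$ it is a finitely generated free $R$-module. Remove the strata from $Q$ one at a time, in the order given in \ref{strat}. By descending induction, the sequences of Lemma \ref{etale}(4) break into short exact sequences of free $R$-modules in even degrees. So $E_G^*(Q)$ is even and $E_G^0(Q)$ is free over $R$.

Let $i\colon Q\to\PP V$ be the inclusion. The invariant section $\xi_0$ trivializes $\cO(2)$ on $\PP V\setminus Q$. Hence $c_1(\cO(2))=i_*(a)$ for some $a\in E_G^0(Q)$. Since $2^n\leq N-1$, we may form the composite of $E^*(BG)$-linear maps
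\[
E^*(BG)\xrightarrow{\ a\ }E_G^*(Q)\xrightarrow{\ i_*\ }E_G^*(\PP V)\longrightarrow E^*(BG),
\]
where the last map takes the coefficient of $t^{2^n}$. The composite is multiplication by an element of $E^0(BG)$. By Lemma \ref{etale}(5) this element restricts to a unit on the trivial subgroup, so it is a unit. Thus $E^*(BG)$ is a retract of $E_G^*(Q)$ as an $R$-module. Since $R$ is local, $E^0(BG)$ is free.
\end{proof}

\section{From flatness to odd classes}\label{sec:main}

We now specialize to $q=3$ and show that the bound in Theorem \ref{flat} cannot be improved. Let $G_N=O_N(\F_3)$ be the isometry group of the sum of $N$ squares, and let $A_N=\{\pm1\}^N$ be its subgroup of diagonal matrices. The spinor norm is trivial on $A_N$. The symmetric group $\Sigma_N$ acts on
\[
E^0(BA_N)=E^0[[x_1,\dots,x_N]]/([2](x_1),\dots,[2](x_N))
\]
by permuting the variables.

\begin{lemma}\label{doublecoset}
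For $u\in E^0(BA_N)$ we have
\[
\res_{A_N}\tr_{A_N}^{G_N}(u)\equiv\sum_{w\in\Sigma_N}w\cdot u \pmod 2.
\]
\end{lemma}
\begin{proof}
Write $A=A_N$. To $g\in G_N$ attach the bipartite graph on the rows and columns of $g$ that has an edge for each nonzero entry. It depends only on the double coset $AgA$. Let $(I_1,J_1),\dots,(I_r,J_r)$ be its components. Each $I_j\times J_j$ block of $g$ is an orthogonal matrix, so $|I_j|=|J_j|$.

For $a,a'\in A$ we have $ag=ga'$ if and only if, for each $j$, the entries of $a$ on $I_j$ and the entries of $a'$ on $J_j$ all have one common value. Hence the term of the double coset formula indexed by $AgA$ depends only on the set of components. The number of double cosets with given components is $\prod_j\delta(|I_j|)$, where $\delta(m)$ is the number of double cosets in $A_m\backslash G_m/A_m$ with connected graph. We have $\delta(1)=1$, and the double cosets with all $|I_j|=1$ contribute $\sum_w w\cdot u$. It therefore suffices to show that $\delta(m)$ is even for $m\geq2$.

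The norm of a vector in $\F_3^m$ is the number of its nonzero coordinates modulo $3$. So for $m=2$ and $m=3$ every element of $G_m$ is a monomial matrix, and $\delta(m)=0$.

For $m\geq4$, let $w$ be the permutation matrix of a $4$-cycle. It acts by right multiplication on the double cosets with connected graph. If it fixed $A_mgA_m$, then $gw=aga'$ for some $a,a'\in A_m$. The element $wa'=g^{-1}ag$ would then have order at most $2$, although its image in $\Sigma_m$ has order $4$. So every orbit of $\langle w\rangle$ has even size.
\end{proof}

For the application to centralizers we allow several orthogonal factors. With $\tau\colon D\to C_2$ and $P=\ker\tau$ as in \ref{testgroup}, put
\[
\Gamma_{N_1,\dots,N_r}=(G_{N_1}\times\dots\times G_{N_r})\times_{C_2}D,
\]
where the first factor maps to $C_2$ by the product $\theta$ of the spinor norms.

\begin{proposition}\label{retract}
If $N_i\leq2^n$ for all $i$, then $E^*(BP)$ is a retract of $E^*(B\Gamma_{N_1,\dots,N_r})$ as a graded $E^*$-module.
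\end{proposition}
\begin{proof}
Write $\Gamma=\Gamma_{N_1,\dots,N_r}$, $G=\prod G_{N_i}$, $A=\prod A_{N_i}$, and $G_0=\ker\theta$. If $\theta$ is trivial then $\Gamma=G\times P$ and the claim is clear. Otherwise $G_0\times P$ has index $2$ in $\Gamma$. An element outside this subgroup acts on $E^*(BG_0)$ and on $E^*(BP)$ by involutions $\gamma$ and $\beta$.

The monomials with all exponents less than $2^n$ form a basis of $E^0(BA_N)$. If $N\leq2^n$, the monomial $x_1^{N-1}x_2^{N-2}\cdots x_{N-1}$ belongs to this basis and has trivial stabilizer in $\Sigma_N$. Let $u\in E^0(BA)$ be the external product of these monomials for $N=N_1,\dots,N_r$. By Lemma \ref{doublecoset}, $\res_A\tr_A^G(u)$ is nonzero modulo $\fm$. Choose an $E^0$-linear map $\phi\colon E^0(BA)\to E^0$ that sends it to $1$. Put
\[
y=\tr_A^{G_0}(u),\qquad c=\phi(\res_Ay),\qquad c'=\phi(\res_A\gamma y).
\]
Since $\res_{G_0}\tr_{G_0}^G(y)=y+\gamma y$, we have $c+c'=1$.

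Now consider the composite
\[
E^*(BP)\longrightarrow E^*(B\Gamma)\xrightarrow{\ \res\ }E^0(BA)\otimes_{E^0}E^*(BP)\xrightarrow{\ \phi\otimes1\ }E^*(BP),
\]
whose first map is $z\mapsto\tr_{G_0\times P}^\Gamma(y\times z)$. This transfer restricts on $G_0\times P$ to $y\times z+\gamma y\times\beta z$, so the composite is $c+c'\beta$. It is invertible because
\[
(c+c'\beta)(c-c'\beta)=c^2-c'^2=1-2c'
\]
is a unit in $E^0$.
\end{proof}

The theorem of the introduction is the case $r=1$ of the following result.

\begin{theorem}\label{main}
Let $n\geq2$. The group $\Gamma_{N_1,\dots,N_r}$ is $E_n$-good if and only if $N_i>2^n$ for some $i$.
\end{theorem}
\begin{proof}
Suppose that $N_i>2^n$. The spinor norm of $G_{N_i}$ is flat at height $n$ by Theorem \ref{flat}, and the other orthogonal factors are good. So $\theta$ is flat at height $n$ by Lemma \ref{criteria}. By Proposition \ref{basechange}, $E^*(B\Gamma_{N_1,\dots,N_r})$ is a sum of copies of $E^*(BD)$, which is free and even by Proposition \ref{test}.

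Suppose instead that $N_i\leq2^n$ for all $i$. If $\Gamma_{N_1,\dots,N_r}$ were $E_n$-good, then $P$ would be $E_n$-good by Proposition \ref{retract}, since $E^0$ is local. This contradicts Proposition \ref{test}.
\end{proof}

\section{Examples of groups of finite height}

Every finite group is $E_1$-good, so Theorem \ref{main} says that
\[
\hgt(\Gamma_{N_1,\dots,N_r})=n\qquad\text{whenever}\qquad 2^n<\max_iN_i\leq2^{n+1}\text{ and } n\geq1.
\]
In particular the function $\hgt$ takes every value in $\{1,2,\dots,\infty\}$. Our family is also closed under taking centralizers of diagonal matrices, and this shows that \eqref{bsineq} is optimal.

\begin{corollary}\label{sharp}
For all $n,h\geq1$ there are a finite group $\Gamma$ and an $h$-tuple $\alpha$ of commuting involutions in $\Gamma$ such that
\[
\hgt(\Gamma)=n+h\qquad\text{and}\qquad\hgt(C_\Gamma(\alpha))=n.
\]
In particular, for every $m\geq2$ there is an $E_m$-good group containing an involution whose centralizer is not $E_m$-good.
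\end{corollary}
\begin{proof}
Let $N=2^{n+h}+1$ and $\Gamma=\Gamma_N$. Divide the coordinates into $2^h$ blocks, one of size $2^n+1$ and the others of size $2^n$. Choose $a_1,\dots,a_h\in A_N$ so that their common eigenspaces are these blocks. The elements $(a_i,1)$ lie in $\Gamma$, and we let $\alpha$ be the tuple that they form. The centralizer of the $a_i$ in $G_N$ is the product of the orthogonal groups of the blocks, and $\theta$ restricts to the product of their spinor norms. Hence $C_\Gamma(\alpha)=\Gamma_{2^n+1,2^n,\dots,2^n}$, and Theorem \ref{main} applies to both groups.
\end{proof}

\begin{example}
The group $\Gamma_5$ has even Morava $K$-theory at heights $1$ and $2$, and it has nonzero odd classes at every height $n\geq3$. For $a=\mathrm{diag}(-1,-1,1,1,1)$, the centralizer of $(a,1)$ is $\Gamma_{2,3}$, which already has odd classes at height $2$.
\end{example}

The freeness theorem also gives information about some finite simple groups.

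\begin{corollary}
If $q$ and $N$ are odd and $N>2^n$, then $\Omega_N(\F_q)$ is $E_n$-good at the prime $2$.
\end{corollary}
\begin{proof}
Rescale the form so that its determinant is a square. Then $\theta(-1)=1$ and $\ker\theta=\Omega_N(\F_q)\times\{\pm1\}$. This kernel is $E_n$-good by Theorem \ref{flat} and Proposition \ref{basechange}, applied to the character of the trivial group. Hence so is its retract $\Omega_N(\F_q)$.
\end{proof}

We leave open whether $\hgt$ takes every value on $2$-groups, and whether it takes every value on finite groups at an odd prime. Our proof uses the full orthogonal group through its action on the quadric, and a quadric only sees the prime $2$.

\end{document}
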